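\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}
\title[Rigidity of del Pezzo fibrations of degree 1]
{A rigidity criterion for del Pezzo fibrations of degree 1 with arbitrary terminal singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{definition}[theorem]{\sc Definition}
\numberwithin{equation}{section}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\POn}{{{\mathbb P}^1}}
\newcommand{\KK}{{\mathbb K}}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}
\begin{abstract}
We give a necessary and sufficient condition for a Mori fibration on del Pezzo
surfaces of degree 1 over $\POn$ to be birationally rigid, with no restriction on
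its terminal singularities. It is Grinenko's condition on linear systems, tested
along components of the Kodaira fibres of the anticanonical elliptic pencil. In
particular, such a fibration is rigid unless its generic fibre has an equation
$y^2=x^3+ax+b$ with $\deg_ta\le12$ and $\deg_tb\le18$. This bound is optimal.
\end{abstract}
\maketitle

Pukhlikov proved that smooth del Pezzo fibrations of degree 1 and 2, and general
ones of degree 3, are birationally rigid if they are sufficiently twisted over the
base (\cite{Pu}). Prompted by Shokurov's request for a criterion, Grinenko
conjectured that a Mori fibration $V/\POn$ of degree at most 3 is rigid exactly when
it satisfies the {\it $K$-condition}: no system $|-nK_V-lF|$ with $l>0$, where $F$
is a fibre, is nonempty and free from fixed components (\cite{Gr1}).

In degree 1 this condition is necessary (\cite{Gr1}). It is sufficient when $V$ is
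smooth (\cite{Gr2}), and when $V$ is a hypersurface in a toric
$\PP(1,1,2,3)$-bundle with only $\frac12(1,1,1)$ points (Okada, \cite{Ok}). In
degree 2 it is not sufficient (\cite{Ab}), and it has been proposed to test it only
on semistable models (\cite{BCZ}; \cite{AFK}, conjecture 6.7). The Sarkisov program
shows that it is enough to test it on {\it all} Mori fibrations with the given
generic fibre (see \cite{BCZ}, \cite{CS}). The difficulty is to control these
models. Those of small index are studied in \cite{Pa}, \cite{Gr3}, \cite{Lo} and
\cite{AFK}.

Here we treat degree 1 without any assumption on the singularities. Each fibre of
each model turns out to be a component of a Kodaira fibre of the anticanonical
elliptic pencil (lemma \ref{kodaira}). This replaces the exclusion of maximal
singularities by intersection theory on elliptic surfaces. The outcome is a
criterion of rigidity (theorem \ref{main}) which divides the nonrigid fibrations
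into five classes. Three of them are described in closed form by the Kodaira fibres
and, in one case, the $(-2)$-curves of a K3 surface. The other two are restricted
numerically, but their description still involves the $K$-condition. As a
consequence we find the optimal bound for the degree of the equation of a nonrigid
fibration (theorem \ref{height}). Every fibration beyond this bound is nonrational,
whatever its singularities.

\section{Preliminary.}

The ground field $k$ is algebraically closed of characteristic $0$, and
$\KK=k(t)$ is the function field of $\POn$. Mori fibrations are projective,
$\mathbb Q$-factorial and terminal. We fix a Mori fibration $V/\POn$ whose generic
fibre $S$ is a del Pezzo surface of degree 1, so that $\Pic S=\mathbb Z[-K_S]$.

\begin{definition}[\cite{Gr1}]
$V/\POn$ is rigid if every birational map from $V$ to a Mori fibration $V'/T$
covers a birational map $\POn\dasharrow T$.
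\end{definition}

A {\it model} is a Mori fibration $\pi:U\to\POn$ with generic fibre $S$. Its fibres
are irreducible. We write $F_P$ for the reduced fibre over $P\in\POn$, $F$ for the
class of a full fibre, and $a(E,U)$ for the discrepancy of a divisor $E$. Besides
the minimal model program (MMP) and vanishing theorems (\cite{KM}), we use the
following facts.

\begin{proposition}\label{known}
(i) Any birational map from $S$ to a two-dimensional Mori fibration over $\KK$ is
an isomorphism {\rm(\cite{Is}, theorem 2.6)}.

\noindent (ii) Let $\chi:U\dasharrow V'$ be a birational map to a Mori fibration
$\pi':V'\to T$, and let $\mc M\equiv-nK_U+lF$ be the strict transform of a very
ample system $|-n'K_{V'}+\pi'^*A|$ with $A$ ample. If $K_U+\frac1n\mc M$ is
canonical and nef, then $\chi$ is an isomorphism of fibrations
{\rm(\cite{Co1}, theorem 4.2)}.

\noindent (iii) Let $\mc M$ be a system without fixed components on a smooth
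surface. If $c\mc M$ is not log canonical at a point, then the local intersection
number of two general members there exceeds $4/c^2$
{\rm(\cite{Co2}, theorem 3.1)}.

\noindent (iv) The fibres of a model have multiplicity at most 6
{\rm(\cite{MP}, theorem 1.1)}.
\end{proposition}

\noindent{\bf Equations.} The anticanonical ring of $S$ is the factorial ring
$$
R=\bigoplus_n R_n=\KK[u,v,x,y]/(y^2-x^3-a(u,v)x-b(u,v)),
$$
where $u,v,x,y,a,b$ have degrees $1,1,2,3,4,6$. Thus $k(V)$ is the function field
of an elliptic curve over $\KK(u/v)$. Its origin $O$ lies over the base point of
$|-K_S|$. The monomials $e_0=1$, $e_2=x$, $e_3=y$, $e_4=x^2$, $e_5=xy,\dots$ form
a basis of $R$ over $\KK[u,v]$, and $e_i/u^i$ has a pole of order $i$ along $O$.

We say that the equation has {\it type} $(p,q)$, where $p\ge q$, if
\begin{itemize}
\item the coefficient of $u^iv^j$ in $a$ or $b$ is a form of degree $ip+jq$ on
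$\POn$, and
\item at no point of $\POn$ does $a$ vanish to order $\ge4$ and $b$ to order $\ge6$.
\end{itemize}
Such an equation defines a Weierstrass fibration over the ruled surface
$B=\mathbb F_{p-q}$, on which $u=0$ and $v=0$ are disjoint sections with squares
$q-p$ and $p-q$. Conversely, each $\POn$-bundle with generic fibre
$\operatorname{Proj}\KK[u,v]$ carries such an equation. The coordinates at
$t=\infty$ are
\begin{equation}\label{infty}
t^{-q}u,\qquad t^{-p}v,\qquad t^{-2(p+q)}x,\qquad t^{-3(p+q)}y.
\end{equation}
We have $p\ge1$, since $S$ is not defined over $k$. If $p\le3$ then $q\ge0$, since
otherwise $u\mid a$, $u^2\mid b$, and $S$ is singular.

The {\it height} $h(V)$ is the least possible $p$. Equivalently, it is the least
$h$ such that $S$ has an equation polynomial in $t$ with $\deg_ta\le4h$ and
$\deg_tb\le6h$.

\medskip
\noindent{\bf Weights.} Let $E$ be a prime divisor of the field $k(V)$ lying over
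$P$, and $t_P$ a local parameter at $P$. For $0\ne f\in R_n$ we regard
$f\cdot(dt_P)^{-n}$ as a rational section of $-nK$ on a variety containing $E$, and
write $\ord_Ef$ for its order. Put $\nu_E(f)=\ord_Ef/\ord_Et_P$. If $H_f$ is the
closure of the curve $f=0$ in a model $U$, then
\begin{equation}\label{change}
\nu_E(f)=\nu_{F_P}(f)+\frac{\ord_EH_f-n\,a(E,U)}{\ord_Et_P}.
\end{equation}

A {\it collection} $\Theta=(\Theta_P)$ consists of one divisor over each $P$, equal
to the fibre of $V$ for almost all $P$. The {\it weight} of $f\in R_n$ is
$$
w(f)=w_\Theta(f)=2n+\sum_P\nu_{\Theta_P}(f).
$$
It is additive on products and vanishes on $\KK^*$. The lattices
$\{f\in R_1:\nu_{\Theta_P}(f)\ge0\}$ are the stalks of a bundle of rank 2 on
$\POn$. Let $\mc W_\Theta$ be its twist by $\mc O(2)$.

\begin{definition}
A collection violates the $K$-condition if $R$ contains two coprime homogeneous
elements of positive weight.
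\end{definition}

For the collection of fibres of a model $U$ we have $H_f\equiv-nK_U-w(f)F$ and
$\mc W_\Theta=\pi_*\mc O(-K_U)$. So in this case we recover Grinenko's condition.

\medskip
\noindent{\bf Markings.} Let $C$ be a prime divisor of the field $\KK(u/v)$ over
$P$, and $m_C=\ord_Ct_P$. Let $\mc E$ be the minimal regular model of our elliptic
curve over the valuation ring of $C$ (\cite{Si}, chapter IV). Its geometric closed
fibre is a Kodaira fibre with components $\Gamma_i$, of which $\Gamma_0$ meets $O$.
The canonical sheaf of $\mc E$ is trivial.

Take an equation over a ruled surface $B$, in its coordinates at $P$, and suppose
that $v\ne0$ at the centre of $C$. In the chart $v=1$ put
$\kappa_C=\lfloor\min(\frac14\ord_Ca,\frac16\ord_Cb)\rfloor$. The section $v$ is
inverse to the form $dt_P\wedge du\wedge dx/y$, and $dx/y$ has order $-\kappa_C$
with respect to the N\'eron differential. Hence
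\begin{equation}\label{neron}
\nu_{\Gamma_i}(v)=\frac{\kappa_C-a(C,B)}{m_C}\qquad\text{for all }i.
\end{equation}

A component $\Theta_P$ of the closed fibre of $\mc E$ is a Galois orbit of curves
$\Gamma_i$. We call it {\it admissible} in two cases.
\begin{itemize}
\item $\Theta_P=\Gamma_0$. Then we put $T_P=\emptyset$, $Z_P=0$ and $\gamma_P=0$.
\item $\Theta_P\ne\Gamma_0$, and the union $T_P$ of the remaining $\Gamma_i$ is
connected. Then we define $Z_P=\sum_{\Gamma_i\subset T_P}\zeta_i\Gamma_i$ by
$(O+Z_P)\cdot\Gamma_i=0$ for $\Gamma_i\subset T_P$, and put $\gamma_P=\zeta_0$.
\end{itemize}
In the second case $T_P$ is an $ADE$ configuration and $(\zeta_i)$ is a column of
its inverse Cartan matrix. All entries of that matrix are positive. If $\Theta_P$
is a single curve $\Gamma_i\neq\Gamma_0$ of multiplicity one, then $\gamma_P$ is
Shioda's local contribution to the height pairing (\cite{Sh}):
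$$
\begin{array}{c|c|c|c|c|c}
{\rm I}_n&{\rm III}&{\rm IV}&{\rm I}_n^*&{\rm IV}^*&{\rm III}^*\\ \hline
i(n-i)/n&1/2&2/3&1\text{ or }1+n/4&4/3&3/2
\end{array}
$$

\begin{definition}
A marking is a collection in which each $\Theta_P$ is an admissible component over
some divisor $C_P$. We put $m_P=m_{C_P}$. The marking is regular if all $m_P=1$.
In that case the $C_P$ are the fibres of a $\POn$-bundle $B$, the type of the
marking is the type of the equation over $B$, and $\gamma=\sum_P\gamma_P$.
\end{definition}

For a regular marking, (\ref{infty}) and (\ref{neron}) give
$$
w(u)=2-q,\qquad w(v)=2-p,\qquad \mc W_\Theta=\mc O(2-q)\oplus\mc O(2-p).
$$
Restrict the equation to the geometric generic member of the free system $|v=0|$
on $B$, and let $Y$ be the resulting minimal elliptic surface. Its fibre over
$P\in\POn(k)$ is the Kodaira fibre at $C_P$. Its other fibres are irreducible,
because $S$ is a del Pezzo surface. On $Y$ we have $O^2=-p$, and the divisor
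$$
D=O+\sum_PZ_P
$$
satisfies $D^2=D\cdot O=\gamma-p$ and $D\cdot F=1$. If $p=2$, then $Y$ is a K3
surface.

\section{The main result.}

\begin{theorem}\label{main}
Let $V/\POn$ be a Mori fibration on del Pezzo surfaces of degree 1. Then $V$ is
rigid if and only if every marking satisfies the $K$-condition. More precisely,
$V$ is nonrigid if and only if it has a marking of one of the following kinds:
\begin{itemize}
\item[(A)] regular, of type $(1,0)$ or $(1,1)$;
\item[(B)] regular, of type $(2,q)$ with $q\le1$ and $\gamma>q$;
\item[(C)] regular, of type $(2,2)$ with $\gamma>2$, such that every $(-2)$-curve
on $Y$ disjoint from $\operatorname{Supp}D$ lies in a fibre;
\item[(D)] regular, of type $(3,q)$ with $\gamma>\max\{q,2q-1\}$, and violating the
$K$-condition;
\item[(E)] not regular, with all $m_P\le6$ and $H^1(\POn,\mc W_\Theta)=0$, and
violating the $K$-condition.
\end{itemize}
In case {\rm(E)}, if $m_P>1$ at $r$ points, then $S$ has an equation of type
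$(p,q)$ with $p\le3$ and $p+q\le6-r$.
\end{theorem}

\begin{theorem}\label{height}
If $h(V)\ge4$, then $V$ is rigid. There exist nonrigid fibrations of height 3.
\end{theorem}

The first lemma is the argument of \cite{Gr1}, extended from models to
collections.

\begin{lemma}\label{sarkisov}
If $V$ is nonrigid, then some model violates the $K$-condition. If some collection
violates the $K$-condition, then $V$ is nonrigid.
\end{lemma}

\begin{proof}
Let $\mc M\equiv-nK_V+lF$, $n>0$, be a system without fixed components. We first
find a model $U$ on which $K_U+\frac1n\mc M$ is canonical. On $S$ the system has
square $n^2$, so its multiplicities are at most $n$, and $K_S+\frac1n\mc M$ is
canonical and numerically trivial. Resolve $V$ and $\mc M$ and run the
$(K+\frac1n\mc M)$-MMP over $\POn$. On the terminal threefold so obtained,
$K+\frac1n\mc M$ is relatively nef and trivial on the generic fibre. By Zariski's
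lemma it is relatively trivial. Now run the $K$-MMP over $\POn$. Its steps are
crepant for the pair, and by proposition \ref{known}(i) it ends with a model $U$.

Suppose that $V$ is nonrigid, and take for $\mc M$ the system of proposition
\ref{known}(ii) attached to a map that is not fibrewise. Then $K_U+\frac1n\mc M$
is not nef, so it is a negative multiple of $F$. Thus $U$ violates the
$K$-condition.

Conversely, let $f,g$ be coprime and of positive weight for $\Theta$. Taking powers
and multiplying by elements of $\KK^*$, we may assume that they have the same degree
$n$ and that $\nu_{\Theta_P}(f)=\nu_{\Theta_P}(g)=0$ for $P\ne\infty$. Then a general
member $f'$ of the pencil $\mc M$ that they span over $k$ has $w_\Theta(f')>0$.
Choose $U$ for this pencil. By (\ref{change}),
$\nu_{\Theta_P}(f')\le\nu_{F_P}(f')$ for all $P$. So
$K_U+\frac1n\mc M\equiv-\eps F$ with $\eps>0$. Run the absolute MMP for this
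canonical pair. As $\mc M$ has no fixed components, the varieties remain terminal
(\cite{Co1}, proposition 2.6). We reach a Mori fibration on whose fibres the
transform of $F$ is ample, so $V$ is nonrigid.
\end{proof}

\begin{lemma}\label{kodaira}
The fibres of a model $U$ form a marking, and $T_P$ consists of all the $\Gamma_i$
that do not belong to $F_P$. For $\Gamma_i\subset T_P$ we have
$a(\Gamma_i,U)\le\zeta_i$. These inequalities are strict if the transform on
$\mc E$ of a general very ample divisor of $U$ meets $T_P$.
\end{lemma}

\begin{proof}
The valuation of $F_P$ restricts to a divisorial valuation $C$ of $\KK(u/v)$, so
$F_P$ has a centre on the corresponding $\mc E$. Take $f\in R_n$ such that $H=H_f$
is a general very ample divisor and $\nu_{F_P}(f)=0$. Put $a_i=a(\Gamma_i,U)$.
Since $U$ is terminal, $a_i>0$ unless $\Gamma_i$ belongs to $F_P$, in which case
$a_i=0$. By (\ref{change}), the divisor of $f$ on $\mc E$ is
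$$
H-nO-n\sum a_i\Gamma_i .
$$

The divisor $H$ has degree $n$ on the fibres of $\mc E$. Hence its multiplicities
are at most $n$, and $(\mc E,\frac1nH)$ is canonical. If $F_P$ were exceptional over
$\mc E$, all the $a_i$ would be positive and we would get
$$
0=\ord_{F_P}f\le\ord_{F_P}H-n\,a(F_P,\mc E)-n\ord_{F_P}\Big(\sum a_i\Gamma_i\Big)<0 .
$$
So $F_P$ is a component of the closed fibre.

As $K_{\mc E}$ is trivial,
\begin{equation}\label{nef}
\Big(O+\sum a_i\Gamma_i\Big)\cdot\Gamma_j=\frac1nH\cdot\Gamma_j\ge0
\qquad\text{for all }j.
\end{equation}
The curves with $a_i>0$ span a negative definite lattice. By (\ref{nef}), each
connected component of their union must therefore meet $O$. Hence this union is
either empty, or connected and contains $\Gamma_0$. The remaining claims follow by
applying the inverse Cartan matrix of $T_P$ to (\ref{nef}).
\end{proof}

The next two lemmas bound the type.

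\begin{lemma}\label{vanishing}
If a model $U$ violates the $K$-condition, then $H^1(\POn,\pi_*\mc O(-K_U))=0$.
\end{lemma}

\begin{proof}
Take a system $\mc M\equiv n(-K_U-\eps F)$, $\eps>0$, without fixed components. Let
$\mu:W\to U$ be a log resolution of $U$ and $\mc M$, and $N$ the fixed part of
$\mu^*\mc M$. For small rational $\delta>0$ the class
$$
-2K_U-\tfrac{2-\delta}n\mc M\equiv-\delta K_U+(2-\delta)\eps F
$$
is ample. So $L=-2\mu^*K_U-\frac{2-\delta}nN$ is nef and big, and
$H^1(W,K_W+\lceil L\rceil)=0$ by the Kawamata--Viehweg theorem. Consequently the
subsheaf
$$
\mc J=(\pi\mu)_*\mc O(K_W+\lceil L\rceil)\subset\pi_*\mc O(-K_U)
$$
has no $H^1$. On $S$ we have $\mc M^2=n^2$. By proposition \ref{known}(iii) the pair
$(S,\frac2n\mc M)$ is log canonical, and so $(S,\frac{2-\delta}n\mc M)$ is Kawamata
log terminal. This means that $\mc J$ has full rank. The quotient by $\mc J$ is a
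torsion sheaf, and the lemma follows.
\end{proof}

\begin{lemma}\label{rounding}
Let $\Theta$ be a marking. There is a regular marking $\Theta'$ with
$\mc W_\Theta\subset\mc W_{\Theta'}$, the inclusion being strict at each point $P$
with $m_P>1$.
\end{lemma}

\begin{proof}
We change $C=C_P$ only at the points with $m_P>1$. Starting from a $\POn$-bundle,
blow up the successive centres of $C$. The exceptional curves have multiplicity one
in the fibre as long as the centres are smooth points of it. So at some step the
centre is, for the first time, the intersection of two curves $C_0$ and $C_1$, both
of multiplicity one. Let $B_0$, $B_1$ be the $\POn$-bundles with these fibres. They
are related by an elementary transformation with centres $Q_0\in B_0$ and
$Q_1\in B_1$.

Choose coordinates on $B_0$ with $Q_0=\{t_P=u=0\}$. Suppose that $a$ and $b$ have
multiplicities at least 4 and 6 at $Q_0$. Then (\ref{neron}) gives $\nu(v)\ge0$ and
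$\nu(u)\ge1$ over $C_1$, so the lattice of $C_1$ strictly contains that of $C_0$.
This cannot hold in both directions. By symmetry we may assume that $a^3$ or $b^2$
has multiplicity less than 12 at $Q_0$.

A curve of multiplicity $\mu$ at $Q_0$ has order at most $\mu\,a(C,B_0)$ along $C$.
Hence $\kappa_C<a(C,B_0)$, and $\nu_{\Theta_P}(v)<0$ by (\ref{neron}). Since $C$ is
centred at $C_0\cap C_1$, the number $\theta=\ord_C(u/v)/m_P$ lies strictly between
0 and 1. So for $\alpha,\beta\in\KK$
$$
\nu_{\Theta_P}(\alpha u+\beta v)
=\nu_{\Theta_P}(v)+\min\{\ord_P\alpha+\theta,\ \ord_P\beta\}.
$$
If this is nonnegative, then $\ord_P\alpha\ge0$ and $\ord_P\beta\ge1$. We can
therefore take for $\Theta'_P$ the component $\Gamma_0$ over $C_0$.
\end{proof}

We now derive the conditions on $\gamma$.

\begin{lemma}\label{largeq}
Let $U$ be a model that violates the $K$-condition, and suppose that its marking is
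regular of type $(p,q)$ with $q\ge2$. Then $\gamma>p+2q-4$, and every curve on $Y$
disjoint from $\operatorname{Supp}D$ lies in a fibre.
\end{lemma}

\begin{proof}
Let $f\in R_n$ have positive weight, and let $j\le n$ be the order of the pole of
$f/u^n$ along $O$. Writing $Y_P$ for the full fibre of $Y$ over $P$, put
$$
N_f=\dv_Y(f/u^n)+jD-\sum_P\nu_{F_P}(f/u^n)\,Y_P .
$$
Then $N_f\equiv jD-lF$, where $l=n(q-2)+w(f)>j(q-2)\ge 0$.

The horizontal part of $N_f$ is effective and is cut out by $f=0$. Its part over
$P$ is supported on $T_P$. That part has nonpositive degree on every curve of
$T_P$, because $N_f$ has degree zero there, and so it is effective. The remaining
vertical components are irreducible fibres with positive coefficients. Thus
$N_f\ge0$, and in particular $j>0$.

Let $f'$ be coprime to $f$ and of positive weight, with $N_{f'}\equiv j'D-l'F$. The
two divisors have no common horizontal component, and $N_{f'}$ is nonnegative on
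each vertical component of $N_f$. Therefore
$$
0\le\frac{N_f\cdot N_{f'}}{jj'}=\gamma-p-\frac lj-\frac{l'}{j'}<\gamma-p-2(q-2).
$$
A horizontal curve disjoint from $\operatorname{Supp}D$ would meet both $N_f$ and
$N_{f'}$ negatively, and so would be a common component.
\end{proof}

\begin{lemma}\label{smallq}
Let $U$ be a model that violates the $K$-condition, and suppose that its marking is
regular of type $(p,q)$ with $p\ge2$ and $q\le1$. Then $\gamma>q$.
\end{lemma}

\begin{proof}
Assume that $\gamma\le q$, so that every $\gamma_P\le1$. A diagonal entry of an
inverse Cartan matrix of type $ADE$ is at most 1 only at an end of $A_n$, at the
middle of $A_3$, and at the end of a longest arm of $D_n$. In each case the whole
column is bounded by 1. So all $\zeta_i\le1$. Let $s\subset U$ be the closure of
the base point of $|-K_S|$.

{\it Step 1: $H_u\cdot H_v=s$ as cycles.} Otherwise $H_u$ and $H_v$ contain a curve
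$\Lambda$ in some fibre $F_P$. We use the coordinates at $P$, so that $u$ and $v$
have order zero along $F_P$. The threefold $U$ is smooth at the generic point of
$\Lambda$. Resolve the pencil $\langle H_u,H_v\rangle$ there by blowing up base
curves, and let $E$ be the last exceptional divisor. The function $u/v$ is
nonconstant on the general fibres of $E\to\Lambda$, so $E$ lies over $C_P$.

Only base curves were blown up, so $1\le a(E,U)\le\ord_EH_v$. By (\ref{change}),
$\ord_Ev\ge0$. But $v$ generates $-K_{\mc E}$, whence $\ord_Ev=-a(E,\mc E)$. It
follows that $E$ is a divisor on $\mc E$, contained in $T_P$. A general very ample
divisor meets $\Lambda$ at general points. Its transform thus meets $E$ in a curve
dominating $C_P$. Since regular models map to the minimal one, it also meets $E$ on
$\mc E$. Lemma \ref{kodaira} now gives $a(E,U)<1$, a contradiction.

{\it Step 2: $H_v\cdot s\le\gamma-q$.} Let $\Sigma\subset\POn$ be a finite set
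outside which $U$ is the smooth family of sextics given by the equation. Take
$f\in R_n$ such that $H_f$ is general, very ample, and misses $s$ over $\Sigma$.
Let $c_P\in\KK$ be the coefficient of $e_n$ in $f$, in the coordinates at $P$.
By (\ref{infty}),
$$
\sum_P\big(\ord_Pc_P-\nu_{F_P}(f)\big)=n(2-p-q)-w(f).
$$
For $P\notin\Sigma$ the summand is the local intersection number of $H_f$ and $s$.
For $P\in\Sigma$, note that $\nu_{\Gamma_0}(f)$ is the least order of a coefficient
of $f$. So the summand is at least
$\nu_{\Gamma_0}(f)-\nu_{F_P}(f)=-n\,a(\Gamma_0,U)\ge-n\gamma_P$. As
$H_f\cdot s=-nK_U\cdot s-w(f)$, we obtain $-K_U\cdot s\le2-p-q+\gamma$. The claim
follows from $H_v\equiv-K_U+(p-2)F$.

{\it Step 3.} There is an element $g\in R_n$ of positive weight that is not divisible
by $u$. Then $H_g\equiv nH_v-lF$ with $l>0$. Write $H_g\cdot H_u=rs+\Lambda'$, where
$\Lambda'$ is effective and does not contain $s$. Intersecting with $F$ shows that
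$r\le n$. By step 1 no component of $\Lambda'$ lies in $H_v$. Using step 2 we get
$$
0\le H_v\cdot\Lambda'=H_g\cdot s-rH_v\cdot s=(n-r)H_v\cdot s-l<0,
$$
which is absurd.
\end{proof}

The last two lemmas prove sufficiency. In them the marking need not come from a
model.

\begin{lemma}\label{caseB}
A marking of kind {\rm(B)} violates the $K$-condition.
\end{lemma}

\begin{proof}
Here $w(u)=2-q>0$ and $w(v)=0$. It is enough to find a function $\phi\in k(V)$ that
is regular along all the $\Theta_P$, is regular on $S\setminus\{uv=0\}$, and has a
pole of some order $r>0$ along $u=0$. Indeed, for $N\gg0$ the product $\phi u^rv^N$
then lies in $R$, is coprime to $u$, and has positive weight.

Let $t_0,t_1$ be homogeneous coordinates on $\POn$. Setting $u=v=1$ gives an
\'etale cover
$$
\mathbb A^2_{t_0,t_1}\setminus\{0\}\to B\setminus\{uv=0\}
$$
of degree $2-q$. We pull everything back to it. The curve $C_P$ becomes a line
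$\ell_P=0$ through the origin. The order $\ord_0$ at the origin is the valuation
lying over the section $u=0$. The equation becomes minimal at this valuation when
$x$ and $y$ are divided by $t_0^{2q}$ and $t_0^{3q}$. So the unique valuation over
the curve $\{u=0\}\subset S$ is
$$
\val\Big(\sum c_ie_i\Big)=\min_i\,(\ord_0c_i+qi),\qquad c_i\in k(t_0,t_1).
$$

Let $M_j$ be the $k[t_0,t_1]$-module of functions $\sum_{i\le j}c_ie_i$ that are
regular along the preimages of all the $\Theta_P$ and whose coefficients have poles
only on lines through the origin. As in the proof of lemma \ref{largeq}, the pole
on $\ell_P=0$ has order at most $j\gamma_P$. So $M_j$ is finitely generated. It is
defined by conditions in codimension one, hence is reflexive, and hence locally
free. Let $d_P$ be the length of its quotient by the span of the $e_i$ at the
generic point of $\ell_P=0$.

The divisor $O+Z_P$ is nef and big on the fibres of $\mc E$. By the base point free
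theorem some multiple $N(O+Z_P)$ has a section $\psi$ that does not vanish at
$O\cap\Gamma_0$. The coefficient of $e_N$ in $\psi$ then has a pole of order exactly
$N\gamma_P$. The functions $1$ and $\psi^me_i$, where $m\ge0$ and $2\le i\le N+1$,
are regular along $\Theta_P$ and triangular with respect to the basis $(e_i)$.
Adding up the pole orders of their leading coefficients, we find
$$
d_P\ge\tfrac12\gamma_Pj^2-O(j).
$$

Choose elements of $M_j$ that form a basis at the origin. The determinant of their
coefficients is a unit times $\prod\ell_P^{-d_P}$, so its order at the origin is
$-\sum d_P$. If all these elements had $\val\ge0$, that order would be at least
$-qj(j+1)/2$. As $\gamma>q$, this is impossible for large $j$. So some element of
$M_j$ has $\val<0$, and its norm to $k(V)$ is the required function $\phi$.
\end{proof}

\begin{lemma}\label{caseC}
A marking of kind {\rm(C)} violates the $K$-condition.
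\end{lemma}

\begin{proof}
Since $D\cdot O=D^2=\gamma-2>0$, the divisor $D$ is nef and big on the K3 surface
$Y$. The curves orthogonal to it are $(-2)$-curves, and by assumption they all lie
in fibres. So $F$ descends to the surface obtained by contracting them, and
$D-\eps Y_\infty$ is semiample for small rational $\eps>0$.

The surface $Y$ and this divisor are defined over $k(u/v)$. Two general sections of
a free multiple $N(D-\eps Y_\infty)$ are thus functions $\phi_1,\phi_2\in k(V)$ with
$\sum_P\nu_{\Theta_P}(\phi_i)\ge N\eps$. On $S$, their polar curves and their common
curves of zeros are among the curves $\alpha u+\beta v=0$ with $\alpha,\beta\in k$.
These linear forms are prime in $R$ and have weight zero. Multiplying $\phi_i$ by
suitable integer powers of them, we get an element of $R$ divisible by none of them.
The two elements so obtained are coprime and have positive weight.
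\end{proof}

\noindent{\sc Proof of theorem \ref{main}.}
In case (A) the elements $u$ and $v$ have positive weight. Together with lemmas
\ref{caseB} and \ref{caseC}, this shows that every marking in the list violates the
$K$-condition. By lemma \ref{sarkisov}, any marking that does so makes $V$ nonrigid.

Conversely, let $V$ be nonrigid. By lemmas \ref{sarkisov}, \ref{kodaira} and
\ref{vanishing}, some model has a marking $\Theta$ that violates the $K$-condition
and satisfies $H^1(\mc W_\Theta)=0$.

Suppose that $\Theta$ is regular. Then the vanishing means $p\le3$. If $p=1$ we are
in case (A). If $p\ge2$, lemmas \ref{largeq} and \ref{smallq} put us in case (B),
(C) or (D). If $\Theta$ is not regular, we are in case (E): the number $m_P$ divides
the multiplicity of $F_P$, which is at most 6 by proposition \ref{known}(iv).

Finally, in case (E) lemma \ref{rounding} gives a regular marking $\Theta'$ with
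$H^1(\mc W_{\Theta'})=0$. Its type satisfies $p\le3$ and
$4-p-q\ge\deg\mc W_\Theta+r\ge r-2$. \qed

\medskip
\noindent{\sc Proof of theorem \ref{height}.}
In each case of theorem \ref{main} there is an equation with $p\le3$. The second
assertion is proposition \ref{example} below. \qed

\section{Remarks.}

\noindent{\bf 1. Estimating the height.} The following observation is in the spirit
of Koll\'ar's stability of equations (\cite{Ko}). Call a pair $(a,b)$ of binary
forms over $k$ {\it unstable} if there is a point where $a$ has multiplicity at
least 3 and $b$ has multiplicity at least 4.

\begin{lemma}\label{git}
If an equation of type $(p,q)$ is not unstable at any point of $\POn$, then
$2h(V)\ge p+q$.
\end{lemma}

\begin{proof}
Give the coefficients of $a$ and $b$ degrees 2 and 3. By the Hilbert--Mumford
criterion the unstable pairs are the common zeros of some $SL_2$-invariants
$I_0,\dots,I_N$ of one degree $d$. Evaluated on our equation, they are forms of
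degree $d(p+q)$ without common zeros, and define a morphism $\POn\to\PP^N$ of that
degree. Any other equation of $S$ differs from ours by an element of $GL_2(\KK)$, so
it defines the same morphism. An equation of height $h$ does so by polynomials of
degree at most $2dh$.
\end{proof}

\noindent{\bf 2. A nonrigid fibration of height 3.} Put
$$
\xi_0=u^2,\qquad \xi_1=uv-tx,\qquad \xi_2=x,\qquad \xi_3=v^2-t^2uv+t^3x .
$$

\begin{proposition}\label{example}
For a general cubic form $c$ over $k$, the surface
$S=\{y^2=c(\xi_0,\xi_1,\xi_2,\xi_3)\}$ is the generic fibre of a nonrigid Mori
fibration of height 3.
\end{proposition}

\begin{proof}
For every finite $t$ the $\xi_i$ are a basis of the forms of degree 2. The same is
true at $t=\infty$ in the coordinates $t'=1/t$, $u$, $v'=v/t$, $x'=\xi_3$, $y$,
because $\xi_1=v'^2-t'^2x'$ and $\xi_2=uv'-t'v'^2+t'^3x'$. In particular $S$ is a
smooth del Pezzo surface of degree 1. The $\xi_i$ satisfy the relation
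\begin{equation}\label{quadratic}
(\xi_2^2-\xi_0\xi_1)\,t^2+2\xi_1\xi_2\,t+(\xi_1^2-\xi_0\xi_3)=0 .
\end{equation}

{\it The Picard group.} The two charts glue to a $\PP(1,1,2,3)$-bundle $X$ over
$\POn$. Consider the morphism $(\xi_0:\dots:\xi_3:y^2)$ from $X$ to
$\PP(1,1,1,1,3)$. The coefficients of (\ref{quadratic}) have only two common zeros
in $\PP^3$, so this morphism is generically finite and contracts no divisor, either
in $X$ or in a general hypersurface $y^2=c$. By \cite{RS}, theorem 1, the class group
of a normal projective variety of dimension at least 4 restricts isomorphically to a
general member of an ample free system. Applying this to the Stein factorization,
we get $\Pic S=\mathbb Z[-K_S]$. The relative MMP now gives a Mori fibration $V$ with
generic fibre $S$.

{\it Nonrigidity.} Put $u=1$. Interchanging the two roots $t$ of (\ref{quadratic}),
while fixing $\xi_1,\xi_2,\xi_3$ and $y$, is an automorphism of $k(V)$. It sends $t$
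to $-t-2\xi_1\xi_2/(\xi_2^2-\xi_1)$, which does not lie in $k(t)$.

{\it The height.} Write $c=\lambda x^3+c_2x^2+c_4x+c_6$, where $c_i$ is a form of
degree $i$ in $u,v$. The Weierstrass coefficients are
$$
a=\lambda c_4-\tfrac13c_2^2,\qquad
b=\lambda^2c_6-\tfrac13\lambda c_2c_4+\tfrac2{27}c_2^3 .
$$
They are related to those in the second chart by $a=t^{12}a'(u,v/t)$ and
$b=t^{18}b'(u,v/t)$. The quadruples $(\lambda,c_2,c_4,c_6)$ with unstable $(a,b)$
have codimension at least 2. Indeed, where $\lambda\ne0$ the codimension is 6, and
where $\lambda=0$ the form $c_2$ must be a square. For each fixed point of $\POn$
the map from cubics to quadruples is linear and surjective. Hence for general $c$
the pair $(a,b)$ is nowhere unstable, and the equation has type $(3,2)$. By lemma
\ref{git}, $h(V)=3$.
\end{proof}

\noindent{\bf 3. Some instances of the criterion.} An equation of type $(2,0)$
defines a nonrigid fibration as soon as one of its Kodaira fibres at the curves
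$C_P$ is reducible, since a component farthest from $\Gamma_0$ is admissible. Call a
Kodaira fibre split if the Galois group preserves each of its components. In type
$(2,1)$ it is enough to have three fibres ${\rm I}_2$, or a fibre ${\rm I}_2$ and a
split ${\rm I}_3$, or one split ${\rm I}_5$. In type $(2,2)$, mark a neighbour of
$\Gamma_0$ in each of three split fibres ${\rm I}_{n_1}$, ${\rm I}_{n_2}$,
${\rm I}_{n_3}$. The condition $\gamma>2$ then reads
$\frac1{n_1}+\frac1{n_2}+\frac1{n_3}<1$.

\medskip
\noindent{\bf 4. What is not proved.} We have not replaced the $K$-condition in
cases (D) and (E) by a numerical one, and we do not claim that every type allowed
there occurs. Proposition \ref{example} shows that these two cases cannot both be
dropped. Rigidity is understood in Grinenko's sense, so nonrigidity may be caused by
a birational self-map, as it is in that example. Degrees 2 and 3, where there is no
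distinguished elliptic pencil, are not treated.

\end{document}
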